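\documentclass[11pt]{amsart}
\usepackage[left=1.2in,right=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\eps{\varepsilon}
\def\dt{\delta}
\def\om{\omega}
\def\lb{\lambda}
\def\pt{\partial}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cG{\mathcal G}
\def\cM{\mathcal M}
\def\cT{\mathcal T}
\def\cW{\mathcal W}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The optimal stability time in the Nekhoroshev theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider analytic $\eps$-perturbations of a quasi-convex integrable Hamiltonian with $n\geq3$ degrees of freedom. For every $r$ between $C\sqrt\eps$ and a small constant, we determine the shortest time in which the actions can drift by $r$, up to a constant factor in its logarithm. There are three regimes. In particular the exponent $1/(2(n-2))$ is attained, and for $n=3$ and nonvanishing frequencies the actions move only by $O(\sqrt\eps)$ during a time $\exp(c\eps^{-1/4})$. Drifting orbits that match the estimates are constructed for every quasi-convex integrable part. We also improve the exponents in the presence of degenerate variables.
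\end{abstract}
\maketitle

\section{Introduction}
In \cite{X}, Xue proved the Nekhoroshev theorem by continuous averaging, and obtained explicit stability constants for the classical exponents $1/(2n)$. In this paper we improve the exponents themselves, and we find their optimal values when there are no degenerate variables.

The system under study is
\begin{equation}\label{eq: main}
H(I,\theta,x,y)=H_0(I)+\eps H_1(I,\theta,x,y),\qquad (I,\theta,x,y)\in\cG\times\T^n\times\cW,
\end{equation}
where $\cG\subset\R^n$ is open and nonempty, $\T=\R/2\pi\Z$, $\cW\subset\R^{2m}$, $n\geq2$ and $m\geq0$. We write $z=(x,y)$ for the degenerate variables and $\om=\nabla H_0$ for the frequency. Norms of vectors are Euclidean, and $E+\sigma$ is the open complex $\sigma$-neighborhood of a set $E$. Two widths of analyticity $\rho,\sigma>0$ are fixed.

The Nekhoroshev theorem \cite{Ne} is an estimate of the form
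\begin{equation}\label{eq: nek}
|I(t)-I(0)|\leq C\eps^b\quad\text{for}\quad |t|\leq\exp(c\eps^{-a}).
\end{equation}
For quasi-convex $H_0$, the exponents $a=b=1/(2n)$ are due to Lochak and Neishtadt \cite{L,LN} and to P\"oschel \cite{Po}. Degenerate variables are included in \cite{N,X}. For $m=0$ one can trade $a$ against $b$ along the line $a=\frac{1-2b}{2(n-1)}$. The part $b\geq1/(2n)$ of this line comes from lowering the cut-off in \cite{Po}, and the part $b<1/(2n)$ is a theorem of Bounemoura and Marco \cite{BM}. For small $b$, the best result we know is that of J.~Zhang and K.~Zhang \cite{ZZ}, who obtain $a=\frac{1-8b}{2(n-2)}$ for $0<b<\frac1{2n+4}$. In the other direction, Bessi \cite{B1,B2} ($n=3,4$) and K.~Zhang \cite{Z} ($n\geq5$) found versions of Arnold's example \cite{A} that diffuse in time $\exp(C\eps^{-1/(2(n-2))})$. These works identify the supremum of the possible values of $a$. They do not decide whether it is attained, nor what the best $a$ is for any $b>0$.

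Our statements use two definitions.

\begin{Def}\label{def: convex}
Throughout, $H_0$ is real analytic on $\cG+\sigma$, with $|\nabla H_0|,|\nabla^2H_0|\leq M_+$ there for some $M_+\geq1$. It is quasi-convex: there are $M_0,M_->0$ such that for real $I\in\cG+\sigma$ and $v\in\R^n$,
\begin{equation}\label{eq: qc}
|\ip{\nabla H_0(I)}{v}|\leq M_0|v|\quad\Longrightarrow\quad\ip{\nabla^2H_0(I)v}{v}\geq M_-|v|^2 .
\end{equation}
We call $H_1$ admissible if it is real analytic with $|H_1|\leq1$ on $(\cG+\sigma)\times(\T^n+\rho)\times(\cW+\sigma)$.
\end{Def}
Uniformly convex functions, as in \cite{X}, satisfy \eqref{eq: qc} even at a critical point.

\begin{Def}
The drift time $\cT(r,\eps)$ is the infimum of the numbers $|t|$ such that, for some admissible $H_1$, some real orbit of \eqref{eq: main} has $I(0)\in\cG$ and $|I(t)-I(0)|=r$, with $z\in\cW$ between the times $0$ and $t$.
\end{Def}

Here is the main theorem in the language of exponents.

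\begin{Thm}\label{Thm: simple}
Let $n\geq3$, $m=0$ and $\inf_\cG|\om|>0$. There are $r_0,c,C>0$ such that for $0\leq b<1/2$ and small $\eps$,
\[\exp\big(c\eps^{-a(b)}\big)\leq\cT(r_0\eps^b,\eps)\leq\exp\big(C\eps^{-a(b)}\big),\]
where
\[a(b)=\begin{cases}
\dfrac{1-2b}{2(n-2)},&0\leq b\leq\dfrac1{2(n-1)},\\[3mm]
\dfrac1{2(n-1)},&\dfrac1{2(n-1)}\leq b\leq\dfrac1{n-1},\\[3mm]
\dfrac{1-2b}{2(n-3)},&\dfrac1{n-1}<b<\dfrac12 .
\end{cases}\]
\end{Thm}

Section~\ref{section: complete} contains the full statements and compares them with earlier results. The normal forms are stated in Section~\ref{section: normal} and proved in Section~\ref{section: proof}. We deduce local stability in Section~\ref{section: local} and global stability in Section~\ref{section: global}. Section~\ref{section: deg} treats degenerate variables. The drifting orbits are built in Section~\ref{section: inst}, which does not depend on the stability proof. One estimate needed there is left to Appendix~\ref{section: appendix}.

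\section{Complete statements and discussion}\label{section: complete}
Put $\dt=\sqrt\eps$. For $n\geq3$ and $r\geq\dt$, define
\[\Phi_0=(r/\dt)^{\frac1{n-2}},\qquad
\Phi=\begin{cases}
(r/\dt)^{\frac1{n-2}},&r\geq\dt^{\frac1{n-1}},\\
\dt^{-\frac1{n-1}},&\dt^{\frac2{n-1}}\leq r\leq\dt^{\frac1{n-1}},\\
(r/\dt)^{\frac1{n-3}},&r<\dt^{\frac2{n-1}}.
\end{cases}\]
The last case does not occur when $n=3$.

\begin{Thm}\label{Thm: sharp}
Let $n\geq3$ and $m=0$. There are $\eps_0,r_0,c,C>0$ such that the following holds for $0<\eps\leq\eps_0$ and $C\dt\leq r\leq r_0$.
\begin{enumerate}
\item In all cases, $\dt^{-1}e^{c\Phi_0}\leq\cT(r,\eps)\leq\dt^{-1}e^{C\Phi}$.
\item If $\inf_\cG|\om|>0$, then $\dt^{-1}e^{c\Phi}\leq\cT(r,\eps)\leq\dt^{-1}e^{C\Phi}$.
\item If $\om$ vanishes at a point of $\cG$, then $\dt^{-1}e^{c\Phi_0}\leq\cT(r,\eps)\leq\dt^{-1}e^{C\Phi_0}$.
\end{enumerate}
For the lower bounds, the constants depend only on $n,\rho,\sigma,M_0,M_\pm$, and in $(2)$ on $\inf_\cG|\om|$. The upper bounds are realized by perturbations that are independent of $I$.
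\end{Thm}

\begin{Thm}\label{Thm: deg}
Let $n\geq2$, $m\geq0$, $0<b<1/2$ and
\[0<a<\min\Big\{\frac{1-2b}{2n-3},\ \frac{1-b}{n}\Big\}.\]
Then $\cT(\eps^b,\eps)\geq\exp(\eps^{-a})$ for small $\eps$. For $n\geq3$ the minimum is the first term.
\end{Thm}

At the radius $\eps^{1/(2n)}$ of \cite{X}, Theorem~\ref{Thm: sharp} replaces $a=\frac1{2n}$ by the optimal value $\frac{n-1}{2n(n-2)}$. For $n=3$ this is $1/3$ instead of $1/6$. If we keep the time $\exp(c\eps^{-1/(2n)})$, then in case (2) the radius drops to $C\eps^{3/(2n)}$. Theorem~\ref{Thm: deg} improves the time exponent of \cite{X} for all the values of $n$ and $m$ considered there.

We do not know whether Theorem~\ref{Thm: deg} is optimal for $m\geq1$. Unlike \cite{X}, we do not compute the constants, so the comparison concerns the limit $\eps\to0$. As in \cite{B1,B2,Z}, the function $H_1$ in our examples depends on $\eps$.

The stability proof builds on three known ideas: resonances increase the stability time \cite{L,Po}; a drifting orbit must cross a resonance \cite{BM}; and away from resonances of low order the perturbation is effectively smaller, so that fast orbits come close to double resonances \cite{ZZ}. We add two ingredients. The first is a nested interval argument, which alternates with averaging and finds a double resonance with no loss in the estimates (Proposition~\ref{Prop: seed}). The second is a repetition of the crossing argument inside a resonance of multiplicity $n-1$, which produces the last two regimes of $\Phi$.

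The examples use Arnold's mechanism \cite{A} and Bessi's variational method \cite{B1}; see also \cite{Be}. We take a concentrated bump as the coupling term, and let the frequency move along a ray issuing from a periodic vector. These choices work for every $H_0$ and give the sharp dependence on $r$.

Below, $c$ and $C$ are positive constants that may change from line to line. They never depend on $\eps$, $r$, the cut-off $K$, the perturbation or the orbit. We write $X\asymp Y$ for $cY\leq X\leq CY$, and $\pi_V$ for the orthogonal projection on $V$.

\section{Normal form}\label{section: normal}
For $\cB\subset\R^n$, let $\cD(\cB;R,s)=(\cB+R)\times(\T^n+s)\times(\cW+s)$. Here $\cW$ may be any subset of $\R^{2m}$, and no constant depends on it. Functions are measured in the supremum norm. A change of variables is an injective real analytic symplectic map. The results of this section are variants of standard ones \cite{LN,Po,X}. We prove them because we need their precise form.

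\begin{Thm}\label{Thm: nf}
Given $M\geq1$ and $0<s\leq1$, there are $A_0\geq1$ and $c_1,C>0$ with the following property. Let $K\geq1$, $0<R\leq s/4$ and $I_0,\om^*\in\R^n$. Let $H=\ip{\om^*}{I}+G(I,z)+f(I,\theta,z)$ be real analytic on $\cD(I_0;4R,s)$, and assume that
\begin{itemize}
\item $|\pt_IG|,|\pt_zG|\leq MR$ and $|f|\leq\eta\leq R^2$;
\item each $k\in\Z^n$ with $|k|\leq K$ has either $\ip{k}{\om^*}=0$ or $|\ip{k}{\om^*}|\geq A_0KR$.
\end{itemize}
Then there is a change of variables $\Psi:\cD(I_0;2R,s/4)\to\cD(I_0;4R,s)$ with
\[H\circ\Psi=\ip{\om^*}{I}+G+\bar f+\tilde f,\qquad|\bar f|\leq C\eta,\quad|\tilde f|\leq C\eta e^{-c_1K},\]
where $\bar f$ contains only harmonics with $|k|\leq K$ and $\ip{k}{\om^*}=0$. The map $\Psi$ moves $I$ and $z$ by at most $\eta/(4R)$. Every real point with $|I-I_0|\leq R$ and $z\in\cW$ is the image of a real point.
\end{Thm}

\begin{Cor}\label{Cor: int}
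In this situation, let $V$ be a subspace containing all $k\in\Z^n$ with $|k|\leq K$ and $\ip{k}{\om^*}=0$. If a real orbit satisfies $|I-I_0|\leq R$ and $z\in\cW$ during a time $T$, then the increment $\Delta I$ of its actions satisfies
\begin{align}
|\pi_{V^\perp}\Delta I|&\leq C\eta\,(R^{-1}+Te^{-c_1K}),\label{eq: plane}\\
|\ip{\om^*}{\Delta I}|&\leq C\eta\,(1+TRe^{-c_1K}).\label{eq: int}
\end{align}
\end{Cor}
\begin{proof}
In the new variables $\pi_{V^\perp}\dot I=-\pi_{V^\perp}\pt_\theta\tilde f$, which gives \eqref{eq: plane}. The function $P=G+\bar f$ commutes with $\ip{\om^*}{I}$, so $|\dot P|=|\{P,\tilde f\}|\leq CR\eta e^{-c_1K}$ by the Cauchy estimates. The value of $P$ at the new point differs by at most $C\eta$ from the value of $G+f=H-\ip{\om^*}{I}$ at the old point. Since $H$ is conserved, \eqref{eq: int} follows.
\end{proof}

We also need one step of nonresonant averaging. Let $\langle f\rangle$ be the mean of $f$ over $\theta$.

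\begin{Lm}\label{Lm: step}
Let $0<R\leq s'\leq s/2\leq1/2$. Let $H=h(I)+g(I,z)+f$ be real analytic on $\cD(\cB;R,s)$, with $|f|\leq\eta$, $|g|\leq\eta'$ and $\eta\leq\eta'\leq c(s')^{n+1}R^2$. Suppose that $|\ip{k}{\nabla h}|\geq R$ on $\cB+R$ for $0<|k|\leq L$. Then there is a change of variables $\Psi:\cD(\cB;R/2,s-s')\to\cD(\cB;R,s)$ with
\[H\circ\Psi=h+g+\langle f\rangle+f_+,\qquad|f_+|\leq C(s')^{-n-1}\big(\eta'R^{-2}+e^{-s'L/4}\big)\eta .\]
It moves $I$ and $z$ by at most $C(s')^{-n-1}\eta/R\leq R/4$. Every real point of $\cD(\cB;R/4,s/4)$ is the image of a real point. The constants depend only on $n$ and $m$.
\end{Lm}

\section{Proof of the normal form results}\label{section: proof}
\subsection{Lie transforms}
Let $\chi$ be real analytic on $\cD(\cB;R,s)$. Choose losses $R'<R$ and $s'<s$ with $0<R'\leq s'$, and assume $|\chi|\leq cR's'$. By the Cauchy estimates, the flow $\phi^t$ of $\chi$, $|t|\leq1$, sends $\cD(\cB;R-R',s-s')$ into $\cD(\cB;R-R'/2,s-s'/2)$. It moves $I,z$ by at most $C|\chi|/s'$ and $\theta$ by at most $C|\chi|/R'$. Measuring derivatives on the second of these domains, we get on the first
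\begin{equation}\label{eq: lie}
|F\circ\phi^t-F|\leq C|\chi|\Big(\frac{|\pt_IF|+|\pt_zF|}{s'}+\frac{|\pt_\theta F|}{R'}\Big)\leq\frac{C|\chi||F|}{R's'} .
\end{equation}
If $h=h(I)$ and $\ip{\nabla h}{\pt_\theta\chi}=f^\sharp$, then $(h+P+f)\circ\phi^1=h+P+(f-f^\sharp)+f'$, where
\begin{equation}\label{eq: rem}
f'=(P+f)\circ\phi^1-(P+f)-\int_0^1(f^\sharp\circ\phi^t-f^\sharp)\,dt .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{Lm: step}]
Let $f^\sharp=\sum_{0<|k|\leq L}f^ke^{i\ip k\theta}$. We obtain $\chi$ by dividing the $k$-th term by $i\ip{k}{\nabla h}$. On $\cD(\cB;R,s-s'/2)$ we have
\[|\chi|\leq C(s')^{-n}\eta/R,\qquad|f-\langle f\rangle-f^\sharp|\leq C(s')^{-n}e^{-s'L/4}\eta .\]
In particular $|f^\sharp|$ is at most $2\eta$ plus the last bound. Apply \eqref{eq: lie} and \eqref{eq: rem} with $P=g$ and losses $R/2$, $s'/2$, and take $\Psi=\phi^1$. Preimages are given by $\phi^{-1}$.
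\end{proof}

\subsection{Proof of Theorem~\ref{Thm: nf}}
We solve the cohomological equation by convolution, as in the proof of Bohr's inequality. Put $\alpha=A_0KR$, and fix an even real $\varphi\in C_c^\infty(-1,1)$ equal to $1$ near $0$. Both $\varphi(\xi)$ and $(1-\varphi(\xi))/(i\xi)$ lie in the Sobolev space $H^1(\R)$, so they are Fourier transforms of integrable functions. Hence
\[f^\flat=\sum_k\varphi\Big(\frac{\ip{k}{\om^*}}\alpha\Big)f^ke^{i\ip k\theta},\qquad
\chi=\sum_k\frac{1-\varphi(\ip{k}{\om^*}/\alpha)}{i\ip{k}{\om^*}}f^ke^{i\ip k\theta}\]
are integrals of the real translates $f(I,\theta+t\om^*/\alpha,z)$ against integrable kernels. With no loss of domain, $|f^\flat|\leq C|f|$, $|\chi|\leq C|f|/\alpha$ and $\ip{\om^*}{\pt_\theta\chi}=f-f^\flat$.

We make a first step with $P=G$ and losses $R$, $s/4$. By \eqref{eq: lie} and \eqref{eq: rem}, the new remainder satisfies $|f_1|\leq CR|\chi|\leq\eta/K$ if $A_0$ is large. On the new domain, $P_1=G+f^\flat$ has $|\pt_IP_1|,|\pt_zP_1|\leq CR$ and $|\pt_\theta P_1|\leq CR^2$.

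We then make $N=\lceil K\rceil$ steps with losses $R/N$, $s/(4N)$, and put $P_{j+1}=P_j+f_j^\flat$. Suppose $|f_i|\leq2^{1-i}\eta/K$ for $i\leq j$. Then $|P_j-P_1|\leq CR^2/K$ and $|\chi_j|\leq CR/(A_0K^2)$, so the $j$-th step is allowed. Use the first bound in \eqref{eq: lie} for $P_1$, and the second for the other terms. This gives
\[|f_{j+1}|\leq CKR|\chi_j|\leq C|f_j|/A_0\leq|f_j|/2 .\]

We end on $\cD(I_0;2R,s/2)$. The function $P_{N+1}-G$ is bounded by $C\eta$, and its harmonics satisfy $|\ip{k}{\om^*}|<\alpha$. Those with $|k|\leq K$ are therefore resonant, and they form $\bar f$. The others sum to at most $C\eta e^{-sK/8}$ on the strip of width $s/4$, and together with $f_{N+1}$ they form $\tilde f$. The total displacement of $I$ and $z$ is at most $C\eta/(A_0R)\leq\eta/(4R)$. The same bound holds for the inverse flows, which proves the last assertion.\qed

\section{Local stability: stability near a given resonance}\label{section: local}
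From now on $s=\frac12\min\{1,\rho,\sigma\}$ and $M=3+8M_+$. This fixes $A_0$ and $c_1$. We call a real analytic $h(I)$ \emph{regular} if $|\nabla^2h|\leq2M_+$ and $h$ satisfies \eqref{eq: qc} with the constants $M_0/2$, $M_-/2$.

Consider a real segment $[I_0,I_0+\ell u]$ in the domain of a regular $h$, with $|u|=1$ and $\ell$ small. Then
\begin{equation}\label{eq: chord}
|h(I_0+\ell u)-h(I_0)|\leq2\ell^2\quad\Longrightarrow\quad\ip{\nabla^2h\,u}{u}\geq M_-/2\ \text{ on the segment.}
\end{equation}
Indeed, $|\ip{\nabla h}{u}|\leq2\ell$ at some point of the segment, so $|\ip{\nabla h}{u}|\leq(2+2M_+)\ell\leq M_0/2$ on all of it.

A subspace of $\R^n$ is \emph{rational} if it is spanned by integer vectors. The next definition involves the cut-off $K\geq1$ and a constant $A$ to be fixed shortly.

\begin{Def}
A trap for $v\in\R^n$ is a pair $(V,R)$, with $V$ rational and $R>0$, such that $|\pi_Vv|\leq R$ and $|\ip kv|\geq AKR$ for all $k\in\Z^n\setminus V$ with $|k|\leq K$.
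\end{Def}

The following is the usual confinement by conservation of energy \cite{BG,L,Po}.

\begin{Thm}[Local stability]\label{Thm: local}
There are constants $B\geq\max\{1,4/M_-\}$ and $R_0>0$ such that the following holds if $A\geq A_0B+1$. Let $h+f$ be real analytic on $\cD(I_0;4BR,s)$, with $h$ regular and $|f|\leq\eta\leq R^2\leq R_0^2$. Let $(V,R)$ be a trap for a vector $v$ with $|v-\nabla h(I_0)|\leq R$. Then every real orbit with $I(0)=I_0$ satisfies
\[|I(t)-I_0|<BR\quad\text{for}\quad|t|\leq\eta^{-1/2}e^{c_1K},\]
as long as $z$ stays in $\cW$.
\end{Thm}
\begin{proof}
Take $\om^*=\pi_{V^\perp}v$ and $G=h-\ip{\om^*}{I}$. Then $|\nabla G|\leq2R+8M_+BR\leq MBR$. For $k\notin V$ with $|k|\leq K$ we have $|\ip{k}{\om^*}|\geq(A-1)KR$. So Theorem~\ref{Thm: nf} applies with radius $BR$. Suppose $|\Delta I|$ reaches $BR$ for the first time within the stated interval. By \eqref{eq: int},
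\[|\ip{\nabla h(I_0)}{\Delta I}|\leq2BR^2+C(\eta+\sqrt\eta\,BR)\leq CBR^2,\]
with $C$ independent of $B$. Conservation of energy gives $|\Delta h|\leq2\eta$. By \eqref{eq: chord} and Taylor's formula, $M_-B^2R^2/4\leq2R^2+CBR^2$. This is false for large $B$.
\end{proof}

We now fix $A=(A_0+2)(2+3BM_+)$. For rational $V$, let $|V|\geq1$ be the covolume of $V\cap\Z^n$ in $V$, with $|\{0\}|=1$. For $\lb>0$, put
\[R_\lb(V)=\frac{\lb\,\big((A+2)K\big)^{\dim V}}{|V|}.\]
We say that $v$ is \emph{$(V,\lb)$-resonant} if $|\pi_Vv|\leq R_\lb(V)$. The next lemma is a form of P\"oschel's geometric lemma \cite{Po}.

\begin{Lm}\label{Lm: chain}
Let $v$ be $(V,\lb)$-resonant. Let $k\in\Z^n\setminus V$ satisfy $|k|\leq K$ and $|\ip kv|<AKR_\lb(V)$, and put $V'=V+\R k$. Then $v$ is $(V',\lb)$-resonant, and $R_\lb(V')\geq R_\lb(V)$.
\end{Lm}
\begin{proof}
Let $k'=\pi_{V^\perp}k$ and $R=R_\lb(V)$. Then $|V'|\leq|V||k'|\leq K|V|$ and $|\ip{k'}v|\leq(A+1)KR$. Hence $|\pi_{V'}v|\leq R+(A+1)KR/|k'|\leq(A+2)KR/|k'|\leq R_\lb(V')$.
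\end{proof}
After at most $n$ applications of the lemma we reach a trap $(V',R_\lb(V'))$ for $v$, with $V'\supset V$. We call this process \emph{completing} $V$.

\section{Global stability: stability for all orbits}\label{section: global}
Let $m=0$ and $K\geq1$. The arguments are symmetric in time, so we consider an orbit on $[0,T]$ with $I(0)\in\cG$ and
\begin{equation}\label{eq: orbit}
T\leq\dt^{-1}e^{c_1K},\qquad|I(t)-I(0)|\leq r=|I(T)-I(0)|,\qquad C_*\dt\leq r\leq r_0 .
\end{equation}
Here $r_0\leq\sigma/3$ is small. The large constant $C_*$ is chosen last, and $c,C$ do not depend on it. We write $\om(t)=\om(I(t))$ and $\Delta I=I(T)-I(0)$.

\begin{Thm}[Global stability]\label{Thm: global}
Every such orbit has the following properties.
\begin{enumerate}
\item $r<C_*\dt K^{n-2}$.
\item If $n\geq3$, $\inf_\cG|\om|>0$ and $C_*\dt K^{n-1}\leq1$, then $r<C_*\dt K^{n-3}$.
\end{enumerate}
\end{Thm}

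\subsection{Successive averaging along the orbit}
When applied to $H$, Theorem~\ref{Thm: local} requires $R\geq\dt$. We will need smaller traps, so we first reduce the perturbation. For large constants $L$ and $D$, set
\[L_j=4^jL,\qquad w_j=16^{-j}D\dt,\qquad\eta_j=2^{-(n+10)j}\eps,\qquad s_j=(1+2^{-j})s,\]
\[\lb_0=L_j^2w_j=L^2D\dt,\qquad\gamma=1/(64BM_+).\]
A \emph{stage} of index $j$ consists of a compact interval $J_j\subset[0,T]$, possibly a point, and a change of variables. It transforms the orbit on $J_j$ into an orbit with actions $I^j(t)$, and transforms $H$ into
\[h_j(I)+f_j(I,\theta)\quad\text{on }\cD(I^j(J_j);w_j/M_+,s_j),\qquad h_j\text{ regular},\quad|f_j|\leq\eta_j .\]
We put $\om^j(t)=\nabla h_j(I^j(t))$. Stage $0$ is the original system on $J_0=[0,T]$. Later stages are always produced by the next lemma.

\begin{Lm}\label{Lm: stage}
If $L$ and $D$ are large, one can pass from stage $j$ to a stage $j+1$ on any compact interval $J_{j+1}\subset J_j$ on which
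\begin{equation}\label{eq: nr}
|\ip{k}{\om^j(t)}|\geq L_jw_j\quad\text{for all }0<|k|\leq L_j .
\end{equation}
The stages so obtained have the following properties for $t\in J_j$.
\begin{enumerate}
\item $|\om^j(t)-\om^i(t)|\leq\gamma w_i$ for $i\leq j$.
\item If $(V,R)$ is a trap for $\om^j(t)$ and $R\geq w_j$, then $R\geq r/(3B)$.
\end{enumerate}
\end{Lm}
\begin{proof}
Apply Lemma~\ref{Lm: step} with $\cB=I^j(J_{j+1})$, $g=0$, $\eta=\eta'=\eta_j$, radius $R'=w_j/(4M_+)$, cut-off $L_j$ and $s'=2^{-j-1}s$. On $\cB+R'$ the divisors are at least $L_jw_j/2$. Moreover
\[(s')^{-n-1}\eta_j/(R')^2\leq CD^{-2}2^{-j},\qquad(s')^{-n-1}e^{-s'L_j/4}\leq C2^{(n+1)j}e^{-2^jsL/8}.\]
For large $L,D$ both are small uniformly in $j$, so $|f_{j+1}|\leq\eta_{j+1}$. The new domain is large enough, because $R'/4=w_{j+1}/M_+$. Put $h_{j+1}=h_j+\langle f_j\rangle$. The actions and the gradient of the integrable part change by at most $CD^{-2}2^{-j}w_j$, and its Hessian by at most $CD^{-2}2^{-j}$. Summing over the steps, we find for large $D$ that $h_{j+1}$ is regular, that (1) holds, and that the composed change of variables moves the actions by at most $w_0$.

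For (2), suppose $R<r/(3B)$. Let $i\leq j$ be the least index with $R\geq\gamma w_i$. If $i\geq1$, then $R<16\gamma w_i$, so $4BR<w_i/M_+$. If $i=0$, then $r+4BR<\sigma$. In both cases $h_i+f_i$ is defined on $\cD(I^i(t);4BR,s)$, and $\eta_i\leq\gamma^2w_i^2\leq R^2$. By (1), Theorem~\ref{Thm: local} applies to $h_i+f_i$ with $v=\om^j(t)$. The transformed orbit therefore extends to all of $[0,T]$ and stays within $BR$ of $I^i(t)$. In the original variables this gives $r\leq2BR+2w_0<r$, a contradiction.
\end{proof}

\subsection{Finding a double resonance}
A \emph{$\lb$-seed} consists of a stage $j$, a time $t\in J_j$ and a rational $V$ such that $\om^j(t)$ is $(V,\lb)$-resonant and $R_\lb(V)\geq w_j$. Completing a seed gives a trap to which Lemma~\ref{Lm: stage}(2) applies, so we want $\lb$ as small as possible. We work inside a rational subspace $U$ such that
\begin{equation}\label{eq: U1}
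|\ip{k}{\om(t)}|\geq Kr\quad\text{for all }t\in[0,T]\text{ and all }k\in\Z^n\setminus U\text{ with }|k|\leq K .
\end{equation}
For $U=\R^n$ this condition is empty.

\begin{Prop}\label{Prop: seed}
Assume \eqref{eq: U1}.
\begin{enumerate}
\item There is a $(\lb_0/K)$-seed with $t=0$ and $V\subset U$.
\item Let $Q\geq4$. Suppose $l_1,l_2\in U\cap\Z^n$ are linearly independent, $|l_i|\leq QL$, and each $\ip{l_i}{\om(t)}$ takes both values $\pm QLw_0$ on $[0,T]$. Then there is a $(Q\lb_0/K^2)$-seed with $V\subset U$.
\end{enumerate}
\end{Prop}
\begin{proof}
In both parts $\lb\geq\lb_0/K^2$. If we reach a stage with $L_j>K$, then $V=\{0\}$ gives a seed, since $R_\lb(\{0\})=\lb\geq w_j$. So assume $L_j\leq K$, and put $\zeta=L_jw_j$. If $|k|\leq L_j$ and $|\ip k{\om^j(t)}|\leq\zeta$, then $|\ip k{\om(t)}|\leq2Kw_0<Kr$, so $k\in U$. Note also that it is enough to check \eqref{eq: nr} for primitive $k$.

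(1) Take $J_{j+1}=\{0\}$ as long as \eqref{eq: nr} holds at $t=0$. If it fails for a primitive $k$, take $V=\R k$. Then $R_\lb(V)\geq\lb_0/|k|$, which is at least $w_j$ and at least $\zeta/|k|\geq|\pi_V\om^j(0)|$.

(2) The argument resembles the proof of Sierpi\'nski's theorem that an interval has no nontrivial countable partition into closed sets. We maintain the following property, which holds for $j=0$.

\smallskip
$(P_j)$ \emph{There are independent $l_1,l_2\in U\cap\Z^n$ of length at most $QL_j$ such that each $\ip{l_i}{\om^j}$ takes both values $\pm QL_jw_j$ on $J_j$.}
\smallskip

Call $t\in J_j$ \emph{double} if there are independent $k,l\in U\cap\Z^n$ with
\[|k|\leq L_j,\quad|l|\leq QL_j,\quad|\ip k{\om^j(t)}|\leq\zeta,\quad|\ip l{\om^j(t)}|\leq Q\zeta .\]
At such a time, $V=\R k+\R l$ satisfies $|V|\leq|k\wedge l|\leq QL_j^2$ and
\begin{equation}\label{eq: wedge}
|V|\,|\pi_V\om^j|\leq|k\wedge l|\,|\pi_V\om^j|=\big|\ip k{\om^j}l-\ip l{\om^j}k\big| .
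\end{equation}
The right side is at most $2Q\lb_0$. Since $R_\lb(V)=(A+2)^2Q\lb_0/|V|$, we have a seed.

Suppose now that no time is double. We construct stage $j+1$ with the property $(P_{j+1})$. For primitive $k$ with $|k|\leq L_j$, taken up to sign, let
\[Z_k=\{t\in J_j:\ |\ip k{\om^j(t)}|\leq\zeta\}.\]
These finitely many closed sets are pairwise disjoint. There are three cases.

\emph{All the $Z_k$ are empty.} We keep $J_{j+1}=J_j$ and the vectors $l_1,l_2$.

\emph{Exactly one $Z_k$ is nonempty.} Choose $l\in\{l_1,l_2\}$ independent of $k$. There is a subinterval of $J_j$ on which $|\ip l{\om^j}|\leq Q\zeta$ and both values $\pm Q\zeta$ are taken. It misses $Z_k$, as no time is double. Let $J_{j+1}$ be the closure of the component of $J_j\setminus Z_k$ that contains it. This interval has an endpoint $t_1\in Z_k$. Choose the signs of $k$ and $l$ so that $\ip k{\om^j}\geq\zeta$ on $J_{j+1}$, with equality at $t_1$, and $\ip l{\om^j(t_1)}>Q\zeta$. Choose $t_2\in J_{j+1}$ with $\ip l{\om^j(t_2)}=-Q\zeta$.

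\emph{At least two are nonempty.} Among all pairs of times lying in different sets, take a closest pair $t_1\in Z_k$, $t_2\in Z_l$. Let $J_{j+1}$ be the interval between them. Its interior meets none of the sets. Choose the signs so that $\ip k{\om^j}$ and $\ip l{\om^j}$ are positive on it. At $t_1$ the first equals $\zeta$ and the second exceeds $Q\zeta$. At $t_2$ their roles are exchanged.

In the last two cases we take $l-k$ and $l-2k$ as the new vectors. They are independent and have length at most $QL_{j+1}$. Their products with $\om^j$ are at least $(Q-2)\zeta$ at $t_1$, and at most $-(Q-1)\zeta$ at $t_2$.

Thus in every case \eqref{eq: nr} holds on $J_{j+1}$, and both products cover $[-Q\zeta/2,Q\zeta/2]$ there. Replacing $\om^j$ by $\om^{j+1}$ changes them by at most $QL_{j+1}\gamma w_j\leq Q\zeta/4$. As $L_{j+1}w_{j+1}=\zeta/4$, this proves $(P_{j+1})$.
\end{proof}

\subsection{A drift turns the frequency}
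For rational $U$ of dimension at least $2$, put
\[\om^*=\pi_{U^\perp}\om(0),\qquad\nu=|\pi_U\om(0)|+M_+r .\]
Consider the following condition, which is also empty for $U=\R^n$:
\begin{equation}\label{eq: U2}
|\ip{\om^*}{\Delta I}|\leq C\dt\nu,\qquad|\pi_{U^\perp}\Delta I|\leq C\dt .
\end{equation}

\begin{Lm}\label{Lm: turn}
Assume \eqref{eq: U2}. For every $X\geq C|U|\nu/r$ there are independent $l_1,l_2\in U\cap\Z^n$ with $|l_i|\leq X$, $\ip{l_i}{\om(0)}\leq-cXr$ and $\ip{l_i}{\om(T)}\geq cXr$. This also holds when $m\geq1$.
\end{Lm}
\begin{proof}
Put $u=\Delta I/r$, $v_0=\pi_U\om(0)$, $v_1=\pi_U\om(T)$ and $\kappa=(\Delta H_0-\ip{\om^*}{\Delta I})/r$. Since $|\Delta H_0|\leq2\eps$, we have $|\kappa|\leq C\dt\nu/r$. By \eqref{eq: chord},
\[\ip{\om(0)-\om^*}u\leq\kappa-M_-r/4,\qquad\ip{\om(T)-\om^*}u\geq\kappa+M_-r/4 .\]
Here $\om(0)-\om^*=v_0$. The vector $\om(T)-\om^*-v_1=\pi_{U^\perp}(\om(T)-\om(0))$ has product $O(\dt)$ with $u$, by \eqref{eq: U2}. So for $v=\tau v_1-(1-\tau)v_0$ with $0\leq\tau\leq1$,
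\[\ip vu\geq(2\tau-1)\kappa+M_-r/4-C\dt .\]
If $|v|\leq r$, the identity $v=(2\tau-1)v_0+\tau(v_1-v_0)$ gives $|2\tau-1|\nu\leq3M_+r$. Then $|(2\tau-1)\kappa|\leq C\dt$, and $|v|\geq M_-r/8$. Hence the segment $[-v_0,v_1]$ is at distance at least $cr$ from the origin. The unit vector $\xi\in U$ pointing to its nearest point satisfies $\ip\xi{v_0}\leq-cr$ and $\ip\xi{v_1}\geq cr$.

All successive minima of $U\cap\Z^n$ are at least $1$. By Minkowski's second theorem they are at most $C|U|$. So there are two independent lattice vectors within $C|U|$ of $X\xi/2$. Since $|v_0|,|v_1|\leq\nu$, they have the required properties.
\end{proof}

\begin{Prop}\label{Prop: U}
If $U$ has dimension $d\geq2$ and satisfies \eqref{eq: U1} and \eqref{eq: U2}, then $r<C_*\dt K^{d-2}$.
\end{Prop}
\begin{proof}
Suppose $r\geq C_*\dt K^{d-2}$. By Lemma~\ref{Lm: turn} with $X=QL$, Proposition~\ref{Prop: seed}(2) applies with $Q=C|U|\nu/r$. Taking the better of the two parts of that proposition, we get a $\lb$-seed $(j,t,V)$ with $V\subset U$ and $\lb=\lb_0\min\{Q,K\}/K^2$.

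We claim that $R_\lb(V')\leq Cr/C_*$ whenever $V'\subset U$ and $\om^j(t)$ is $(V',\lb)$-resonant. If $V'\neq U$, then $R_\lb(V')\leq C\lb K^{d-1}\leq C\dt K^{d-2}$, as claimed. If $V'=U$, then
\[R_\lb(U)\leq C\dt QK^{d-2}/|U|\leq C\nu/C_*,\qquad\nu\leq|\pi_U\om^j(t)|+3M_+r\leq R_\lb(U)+3M_+r,\]
and the claim follows again.

Now complete $V$. By the claim, a vector $k$ added to a subspace of $U$ has $|\ip k{\om(t)}|\leq CKr/C_*+Kw_0<Kr$, so it lies in $U$ by \eqref{eq: U1}. We therefore end with a trap whose radius satisfies $w_j\leq R\leq Cr/C_*$. This contradicts Lemma~\ref{Lm: stage}(2).
\end{proof}

\subsection{The lower bounds for the drift time}
\begin{proof}[Proof of Theorem~\ref{Thm: global}]
Part (1) is Proposition~\ref{Prop: U} with $U=\R^n$.

For (2), suppose $r\geq C_*\dt K^{n-3}$. Complete the seed given by Proposition~\ref{Prop: seed}(1) for the whole space. We get a trap $(U,R)$ for some $\om^j(0)$, with
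\[r/(3B)\leq R\leq C\dt K^{\dim U-1}\leq C/C_* .\]
The first two inequalities exclude $\dim U\leq n-2$. The last one excludes $U=\R^n$, because $|\om^j(0)|\geq\inf_\cG|\om|-w_0$. So $\dim U=n-1$, and it remains to verify \eqref{eq: U1} and \eqref{eq: U2}.

We have $w_0\leq\min\{r,R\}$, and hence $\nu\leq(2+3BM_+)R\leq C/C_*$. For $k\notin U$ with $|k|\leq K$, our choice of $A$ gives
\[|\ip k{\om(t)}|\geq K(AR-w_0-M_+r)\geq Kr,\qquad|\ip k{\om^*}|\geq K(AR-w_0-\nu)\geq A_0K\nu .\]
The first estimate is \eqref{eq: U1}. By the second, Corollary~\ref{Cor: int} applies to $H$ with center $I(0)$, radius $\nu$ and $\eta=\eps$. It gives $|\ip{\om^*}{\Delta I}|\leq C(\eps+\dt\nu)\leq C\dt\nu$. The line $U^\perp$ is spanned by $\om^*$, and $|\om^*|\geq|\om(0)|-\nu\geq c$. So \eqref{eq: U2} holds, and Proposition~\ref{Prop: U} with $d=n-1$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{Thm: sharp}]
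Take $K=c\Phi_0$ with $c$ so small that $r\geq C_*\dt K^{n-2}$. We have $K\geq1$ when $r/\dt$ is large. By Theorem~\ref{Thm: global}(1) no orbit satisfies \eqref{eq: orbit}, so $\cT(r,\eps)\geq\dt^{-1}e^{c_1K}$.

It remains to treat case (2) for $r\leq\dt^{1/(n-1)}$. In this range $\dt\Phi^{n-1}\leq1$ and $\dt\Phi^{n-3}\leq r$. Thus $K=c\Phi$ satisfies $C_*\dt K^{n-1}\leq1$ and $r\geq C_*\dt K^{n-3}$, where for $n=3$ we use $r\geq C_*\dt$. Also $K\geq1$ for small $\eps$ and large $r/\dt$. We conclude by Theorem~\ref{Thm: global}(2).
\end{proof}

\section{Stability with degenerate variables}\label{section: deg}
When $m\geq1$, the variables $z$ can exchange an energy of order $\eps$ with the actions, even after averaging. The energy argument then fails for traps of radius less than $\dt$. At these scales we use Nekhoroshev's original mechanism, in which an orbit leaves a resonance only for one of lower multiplicity \cite{Ne,GCB}.

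\begin{proof}[Proof of Theorem~\ref{Thm: deg}]
Choose $a'>a$ that still satisfies the hypothesis. With a large constant $C_1$, put
\[r=\eps^b,\quad K=\eps^{-a'},\quad L=(\log\eps)^2,\quad w=\dt K^{1/2},\quad\lb_1=C_1(\eps+\dt K^{-3/2}).\]
The conditions on $a'$ give, as $\eps\to0$,
\begin{equation}\label{eq: small}
L^2wK^{n-2}=o(r),\qquad\lb_1K^n=o(r).
\end{equation}
Suppose an orbit first drifts by $r$ at a time $T\leq\exp(\eps^{-a})\leq e^{c_1K}$. Apply Lemma~\ref{Lm: turn} with $U=\R^n$ and $X=C\nu/r$, and divide $l_1$ by the greatest common divisor of its entries. We obtain a primitive $l$ with $|l|\leq X$ such that $\ip l{\om(t)}$ covers $[-cr,cr]$. Choose $t_0$ with $\ip l{\om(t_0)}=2Lw$. By Theorem~\ref{Thm: local} applied to $H$,
\begin{equation}\label{eq: notrap}
\text{no vector within $\dt$ of $\om(t_0)$ has a trap with }\dt\leq R\leq r/(3B).
\end{equation}

\emph{Case 1: some primitive $k$ with $|k|\leq L$ has $|\ip k{\om(t_0)}|\leq Lw$.} Then $k$ and $l$ are independent. Put $\lb=L^2w\min\{X,K\}/K^2$. Take $V=\R k+\R l$ if $X\leq K$, and $V=\R k$ otherwise. Using \eqref{eq: wedge} in the first case, we see that $\om(t_0)$ is $(V,\lb)$-resonant and that $R_\lb(V)\geq w\geq\dt$. Complete $V$ to a trap $(V',R)$. If $V'\neq\R^n$, then $R\leq CL^2wK^{n-2}=o(r)$. If $V'=\R^n$, then $R\leq CL^2wK^{n-2}\nu/r=o(\nu)$ and $\nu\leq R+2M_+r$, so again $R=o(r)$. This contradicts \eqref{eq: notrap}.

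\emph{Case 2: there is no such $k$.} Apply Lemma~\ref{Lm: step} $N=\lceil3/a'\rceil$ times around $I(t_0)$, starting from radius $w/(2M_+)$ and width $2s$, with $s'=s/(2N)$ and $\eta'=2\eps$. Each step multiplies the bound for the remainder by $C/K$. On a ball of radius $cw$ we arrive at
\[H_0(I)+g(I,z)+f,\qquad|f|\leq\eps^3,\quad|g-\eps\langle H_1\rangle|\leq C\eps/K .\]
The variables $I,z$ have moved by $O(\eps/w)=o(\dt)$. We replace $\cW$ by its real $\dt$-neighborhood. For large $C_1$, the Cauchy estimates give $|\pt_Ig|,|\pt_zg|\leq\lb_1$ on $\cD(I(t_0);cw,s)$, with a smaller $c$. Let $I'(t)$ be the new actions.

One of $I(0)$, $I(T)$ is at distance at least $r/2$ from $I(t_0)$, and we follow the orbit toward it. Completing $\{0\}$ with $\lb=\lb_1$ gives a trap $(V,R)$ for $v=\om(I'(t_0))$. By \eqref{eq: small} and \eqref{eq: notrap}, $\lb_1\leq R<\dt$. Let $t_1$ be the first time at which $I'(t_1)-I'(t_0)=BRu$ with $|u|=1$. Apply \eqref{eq: plane} with radius $BR$, $\om^*=\pi_{V^\perp}v$, $G=H_0+g-\ip{\om^*}I$ and $\eta=\eps^3$. Since $R\geq\eps$, it gives $|\pi_{V^\perp}u|\leq C\eps$. In particular $V\neq\{0\}$. Moreover $\ip\om u=o(1)$ on the segment from $I'(t_0)$ to $I'(t_1)$. By \eqref{eq: qc}, the vector $v'=\om(I'(t_1))$ satisfies $\ip{v'-v}u\geq M_-BR\geq4R$. Hence
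\begin{equation}\label{eq: exit}
|\pi_Vv'|>R,\qquad|\ip k{v'}|\geq(A-M_+B)KR\geq KR\quad\text{for }k\notin V,\ |k|\leq K .
\end{equation}

Now complete $\{0\}$ for $v'$. The space $V$ is spanned by integer vectors of length at most $K$. So every rational $V'\subsetneq V$ has $|V|\leq|V'|K^{\dim V-\dim V'}$, and thus $R_{\lb_1}(V')\leq R/(A+2)$. By the second part of \eqref{eq: exit}, the completion adds only vectors of $V$. By the first part, it does not reach $V$. We obtain a trap for $v'$ of smaller dimension and smaller radius.

We repeat the argument from $t_1$. In $n+1$ repetitions the actions move by at most $(n+1)B\dt$, which is $o(w)$ and $o(r)$, so all of them can be carried out. The dimension cannot drop $n+1$ times, and we have a contradiction.
\end{proof}

\section{Instability: orbits with the optimal drift time}\label{section: inst}
All the upper bounds come from the following proposition, in which $r$ and $\dt$ are free parameters.

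\begin{Prop}\label{Prop: diff}
Given $d\geq3$, $\Lambda\geq1$ and $\rho>0$, there are $c,C>0$ with the following property. Let $g\in C^\infty(\R^d)$ satisfy $\Lambda^{-1}\leq\nabla^2g\leq\Lambda$ and $\Lambda^{-1}\leq-\min g\leq\Lambda$. Let $I^*$ be the point of $\{g=0\}$ at which $\nabla g$ is a positive multiple of $(0,\dots,0,1)$. If $0<r\leq1$ and $0<\dt\leq cr$, there are a real trigonometric polynomial $W$, with $|W|\leq C\dt^2$ on $\T^d+\rho$, and a zero energy orbit of $g(I)-W(\theta)$ on an interval $[0,T]$, such that
\[|I(t)-I^*|\leq Cr,\qquad|I(T)-I(0)|\geq cr,\qquad\log T\leq C\max\big\{r^{-1},(r/\dt)^{\frac1{d-2}}\big\}.\]
\end{Prop}

For the proof, put
\begin{equation}\label{eq: K}
K=C_*\max\big\{r^{-1},(r/\dt)^{\frac1{d-2}}\big\},\qquad\mu=e^{-2\rho K},
\end{equation}
where $C_*$ is again a large constant chosen last. Note that $K\geq C_*$ and $\dt^{-1}\leq K^{d-1}$. So $\mu$ is smaller than any fixed power of $\dt/K$.

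\subsection{The frequency path and the separatrices}
Fix a unit vector $\beta\in\R^{d-2}$ such that
\begin{equation}\label{eq: beta}
|k|\operatorname{dist}(k,\R\beta)^{d-3}\geq c\quad\text{for all }k\in\Z^{d-2}\setminus\{0\}.
\end{equation}
For $d=3$ we take $\beta=1$ and omit the second factor. For $d\geq4$ the classical construction is recalled in the appendix.

On the convex hypersurface $\{g=0\}$ we have $|\nabla g|\asymp1$, and the Gauss map is bi-Lipschitz, with constants depending only on $\Lambda$. Write $I=(p,J)$ and $\theta=(q,\varphi)$ with $p,q\in\R$. For $u\in[r,2r]$, let $I_u=(p_u,J_u)$ be the point of $\{g=0\}$ at which $\nabla g=(0,v_u)$, with $v_u$ a positive multiple of $(u\beta,1)$. Then $|I_u-I_{u'}|\asymp|u-u'|$ and $|I_u-I^*|\leq Cr$.

Let $V_0(q)=\cos^2(q/2)$. Define $P_u(q)\geq p_u$ and a vector field $X_u=(X_u^q,X_u^\varphi)$ by
\[g(P_u(q),J_u)=\dt^2V_0(q),\qquad X_u(q)=\nabla g(P_u(q),J_u).\]
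By uniform convexity,
\begin{equation}\label{eq: X}
X^q_u\asymp P_u-p_u\asymp\dt\sqrt{V_0},\qquad|X_u^\varphi-v_u|\leq CX_u^q,\qquad|X_u-X_{u'}|\leq C|u-u'|^{1/2}.
\end{equation}
For the last bound, suppose $P_{u'}\geq P_u$ at the given $q$, and use
\[c(P_{u'}-P_u)^2\leq g(P_{u'},J_u)-g(P_u,J_u)=g(P_{u'},J_u)-g(P_{u'},J_{u'}).\]
Since $P_u'=\dt^2V_0'/X_u^q$ where $V_0\neq0$, the field $X_u$ is $C\dt$-Lipschitz.

Let $\gamma_u=(q_u,\varphi_u)$ be the solution of $\dot\theta=X_u(q)$ in $\R^d$ with $\gamma_u(0)=0$. It is a separatrix of $g-\dt^2V_0$, along which $q$ runs from $-\pi$ to $\pi$. By \eqref{eq: X},
\begin{equation}\label{eq: sep}
V_0(q_u(t))\leq Ce^{-c\dt|t|},\quad|q_u(t)|\geq c\min\{1,\dt|t|\},\quad|\varphi_u(t)-tv_u|\leq C|q_u(t)| .
\end{equation}

\subsection{The perturbation}
Fix a Schwartz function $\psi\geq0$ on $\R^d$, with $\psi(0)>0$, whose Fourier transform is supported in the unit ball. Put
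\[\Theta(\theta)=\sum_{k\in\Z^d}\psi\big(K(\theta-2\pi k)\big),\qquad V_1=V_0\cdot(1-\Theta),\qquad W=\dt^2V_0+\mu V_1 .\]
We normalize $\psi$ so that $\Theta\leq1$ for all $K\geq1$. Then $0\leq V_1\leq V_0$ and $|\nabla V_1|\leq CK$ on $\R^d$. By Poisson summation, $\Theta$ has only harmonics with $|k|\leq K$, and their coefficients are $O(K^{-d})$. Hence $|W|\leq C(\dt^2+\mu e^{\rho K})\leq C\dt^2$ on $\T^d+\rho$.

For $\xi\in\R^{d-1}$, define the Melnikov potentials and a norm by
\[\cM_u^\pm(\xi)=\int_{\pm t>0}V_1\big(\gamma_u(t)+(0,\xi)\big)\,dt,\qquad\cM_u=\cM_u^++\cM_u^-,\qquad\|\xi\|_u=K\big(\dt|\xi^\parallel|+|\xi^\perp|\big),\]
where $\xi^\parallel$ and $\xi^\perp$ are the components parallel and orthogonal to $v_u$.

\begin{Lm}\label{Lm: mel}
There is a constant $S$ such that, for large $C_*$, we have $\cM_u(\xi)\geq\cM_u(0)+c/K$ whenever $u\in[r,2r]$ and $\|\xi\|_u=S$.
\end{Lm}
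This lemma is proved in Appendix~\ref{section: appendix}.

\subsection{The action of one transition}
Let $g^*$ be the Legendre transform of $g$, and let $\mathcal L(\theta,v)=g^*(v)+W(\theta)$. For $\theta\neq\theta'$ in $\R^d$, let $\cA(\theta,\theta')$ be the infimum of $\int\mathcal L$ over all curves from $\theta$ to $\theta'$, of any duration. If $I^\circ$ is the minimum point of $g$, then $\mathcal L-\ip{I^\circ}v\asymp1+|v|^2$. So the durations of a minimizing sequence stay in a compact subset of $(0,\infty)$, and the infimum is attained by Tonelli's theorem. A minimizer solves the Euler--Lagrange equation, and its duration is at most $C|\theta'-\theta|$. Its energy is zero because the duration is free. The function $\cA$ is continuous by the triangle inequality.

Put $\mathcal S_u(\theta)=\int_0^qP_u+\ip{J_u}\varphi$. Since $g^*$ is uniformly convex with bounded Hessian,
\begin{equation}\label{eq: gap}
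\mathcal L(\theta,v)-d\mathcal S_u(\theta)v=E_u(q,v)+\mu V_1(\theta),\qquad E_u(q,v)\asymp|v-X_u(q)|^2,
\end{equation}
where $E_u=g^*(v)+g(P_u,J_u)-\ip{(P_u,J_u)}v$. Both terms on the right of the identity are nonnegative.

Let $N=\lceil\mu^{-2}\rceil$ and $u_j=r(1+j/N)$ for $0\leq j\leq N$. Choose $Y_0,\dots,Y_{N+1}\in2\pi\Z^{d-1}$ with $|Y_{j+1}-Y_j-Nv_{u_j}|\leq C$, and put $\theta_j(\xi)=(2\pi j,Y_j+\xi)$.

\begin{Lm}\label{Lm: action}
Let $|\xi|,|\xi'|\leq K^d$, $u=u_j$, $\theta=\theta_j(\xi)$ and $\theta'=\theta_{j+1}(\xi')$. Then
\begin{equation}\label{eq: action}
\cA(\theta,\theta')-\mathcal S_u(\theta')+\mathcal S_u(\theta)=\mu\big(\cM_u^+(\xi)+\cM_u^-(\xi')+O(K^{-2})\big).
\end{equation}
The velocity of a minimizer differs from $X_u(q)$ by at most $\mu^{1/4}$ at all times.
\end{Lm}
\begin{proof}
For the upper bound, follow $\theta+\gamma_u(t)$ on $[0,N/3]$ and $\theta'+\gamma_u(t-N)$ on $[2N/3,N]$, and join the two arcs by an affine segment. On the arcs $E_u=0$. By \eqref{eq: sep}, on the segment we have $V_0\leq Ce^{-c\dt N}$, and the velocity is $(0,v_u)+O(K^d/N)$. So the segment contributes $O(K^{2d}/N)=O(\mu K^{-2})$ to the integral of \eqref{eq: gap}. This proves the upper bound.

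Let $\vartheta(t)$, $0\leq t\leq T'$, be a minimizer, and put $Z=\dot\vartheta-X_u(q)$ along it. Since $\cM_u^\pm\leq C/\dt$, the upper bound gives $\int|Z|^2\leq C\mu/\dt$. The velocity is bounded because the energy is zero, so $T'\geq cN$. Choose $t_*=C\dt^{-1}\log K$ such that $\int_{|t|>t_*}V_0(q_u)\,dt\leq K^{-2}$. By Gronwall's inequality, for $0\leq t\leq t_*$,
\[|\vartheta(t)-\theta-\gamma_u(t)|\leq e^{C\dt t_*}\int_0^{t_*}|Z|\leq K^C\sqrt\mu .\]
Hence $\int_0^{t_*}V_1(\vartheta)\,dt\geq\cM_u^+(\xi)-2K^{-2}$. In the same way, the integral over $[T'-t_*,T']$ is at least $\cM_u^-(\xi')-2K^{-2}$. These two intervals are disjoint, and the lower bound follows from \eqref{eq: gap}.

Finally, $\ddot\vartheta$ is bounded by the Euler--Lagrange equation, so $Z$ is $C$-Lipschitz. Therefore $\sup|Z|^3\leq C\int|Z|^2\leq C\mu/\dt\leq\mu^{3/4}$.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop: diff}}
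Fix $\xi_0=\xi_{N+1}=0$, and minimize
\[\sum_{j=0}^N\cA\big(\theta_j(\xi_j),\theta_{j+1}(\xi_{j+1})\big)\]
over the compact set where $\|\xi_j\|_{u_j}\leq S$ for $1\leq j\leq N$. On this set $|\xi_j|\leq S/(\dt K)\leq K^d$.

We have $|J_{u_j}-J_{u_{j-1}}|\leq C\mu^2$, and $|X_{u_j}-X_{u_{j-1}}|\leq C\mu$ by \eqref{eq: X}. The Gronwall argument above then gives $\cM^-_{u_{j-1}}=\cM^-_{u_j}+O(K^{-2})$. By \eqref{eq: action}, the two terms that contain $\xi_j$ add up to
\[\mu\cM_{u_j}(\xi_j)+O(\mu K^{-2})+(\text{a quantity independent of }\xi_j).\]
If $\|\xi_j\|_{u_j}=S$, Lemma~\ref{Lm: mel} shows that replacing $\xi_j$ by $0$ lowers the sum. So the minimum is attained in the interior.

Concatenate the corresponding minimizers. On both sides of the $j$-th junction, $\dot q\geq c\dt-\mu^{1/4}>0$. After a small variation supported near the junction, the curve therefore still passes through a point $\theta_j(\xi)$ with $\|\xi\|_{u_j}<S$, and its action is not smaller. So the Euler--Lagrange equation holds across the junction. The whole curve is a zero energy orbit, of duration $T\leq CN^2\leq e^{CK}$.

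By Lemma~\ref{Lm: action}, on the $j$-th piece the action variable $I=\nabla g^*(\dot\theta)$ is within $C\mu^{1/4}$ of $(P_{u_j}(q),J_{u_j})$, and hence within $C\dt$ of $I_{u_j}$. Thus $|I-I^*|\leq Cr$. Since $|I_{2r}-I_r|\asymp r$ and $\dt/r$ is small, the drift is at least $cr$.\qed

\subsection{Proof of the upper bounds in Theorem~\ref{Thm: sharp}}
We return to $\dt=\sqrt\eps$. If a smooth function has a positive definite Hessian at a point, then near that point it agrees with a uniformly convex function on the whole space with bounded Hessian. To see this, cut off its second order Taylor remainder. We call such a function a convex extension.

By \eqref{eq: qc}, $\om$ does not vanish identically on $\cG$, and where $\om\neq0$ the Gauss map of a level set of $H_0$ is open. So there is $I^*\in\cG$ at which $\om$ is a nonzero multiple of an integer vector. After a linear symplectic change given by a matrix in $GL(n,\Z)$, we may assume that $\om(I^*)$ is a positive multiple of $(0,\dots,0,1)$. This changes distances and widths by fixed factors. We also normalize $H_0(I^*)=0$.

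\emph{The range $r\geq\dt^{1/(n-1)}$.} Let $F(x)=x+\kappa x^2$. For large $\kappa$, the Hessian of $F\circ H_0$ at $I^*$ is positive definite. Let $g$ be a convex extension. Apply Proposition~\ref{Prop: diff} with $d=n$, and with $Cr$ and $c\dt$ in place of $r$ and $\dt$. If $r_0$ is small, the orbit stays where $g=F\circ H_0$. There the zero level of $g-W$ is also the zero level of $H_0-F^{-1}(W)$, where $F^{-1}$ is the local inverse at $0$. The two flows on this level differ by a time change with factor $F'(H_0)\asymp1$. Moreover $|F^{-1}(W)|\leq2|W|\leq\eps$ on the complex strip. In this range $1/r\leq(r/\dt)^{1/(n-2)}$, so $\cT(r,\eps)\leq e^{C\Phi}$.

\emph{The range $\dt^{2/(n-1)}\leq r\leq\dt^{1/(n-1)}$.} The time $\cT$ is nondecreasing in $r$, while $\Phi$ is constant. So the bound at $r=\dt^{1/(n-1)}$ applies.

\emph{The range $r<\dt^{2/(n-1)}$.} Here $n\geq4$. Write $I=(\hat I,I_n)$ and $\theta=(\hat\theta,\theta_n)$. By \eqref{eq: qc}, $H_0(\cdot,I_n^*)$ has a nondegenerate minimum at $\hat I^*$. Let $h$ be a convex extension, let $\ell=Cr$, and put
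\[g(J)=\ell^{-2}h(\hat I^*+\ell J)-1,\qquad J\in\R^{n-1}.\]
This function satisfies the hypotheses of Proposition~\ref{Prop: diff} with $d=n-1$, uniformly in $\ell$. Apply the proposition with $1$ and $c\dt/\ell$ in place of $r$ and $\dt$. Take $H=H_0(I)-\ell^2W(\hat\theta)$, so that the perturbation is bounded by $\eps$. The action $I_n$ is conserved. On $I_n=I_n^*$, the substitution $\hat I=\hat I^*+\ell J$ turns the equations for $(\hat I,\hat\theta)$ near $\hat I^*$ into those of $g-W$, multiplied by $\ell$. We obtain a drift of at least $c\ell\geq r$ in a time at most $\ell^{-1}\exp\big(C(r/\dt)^{1/(n-3)}\big)$, and $\ell^{-1}\leq\dt^{-1}$.

This proves the upper bounds in (1) and (2). In case (3), $H_0$ itself has a nondegenerate minimum in $\cG$. The last construction, applied there to all $n$ actions with $d=n$, gives $\cT(r,\eps)\leq\dt^{-1}e^{C\Phi_0}$.\qed

\medskip
Theorem~\ref{Thm: sharp} is now proved. Theorem~\ref{Thm: simple} is its part (2) with $r=r_0\eps^b$.

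\appendix
\section{Proof of Lemma~\ref{Lm: mel}}\label{section: appendix}
\subsection{Integer vectors near the frequency}
We first recall why $\beta$ exists for $d\geq4$. Let $x_1,\dots,x_{d-2}$ be the roots of $x^{d-2}=2$, with $x_1$ real, and put $\ell_j(k)=\sum_ik_ix_j^{i-1}$. The forms $\ell_2,\dots,\ell_{d-2}$ vanish on a common real line $\R\beta$. For $k\in\Z^{d-2}\setminus\{0\}$, the product $\prod_j\ell_j(k)$ is a nonzero integer. This gives \eqref{eq: beta}.

\medskip\noindent\textbf{Claim 1.} \emph{Given $S$, if $C_*$ is large, then $\|2\pi k\|_u\geq2S$ for all $k\in\Z^{d-1}\setminus\{0\}$ and all $u\in[r,2r]$.}

\begin{proof}
Otherwise $k=(k',k'')\in\Z^{d-2}\times\Z$ lies within $S/K$ of $\tau(u\beta,1)$ for some $|\tau|\leq S/(\dt K)$. If $k'=0$, then $|\tau|\leq S/(Kr)$, so $|k''|\leq2S/(Kr)\leq2S/C_*<1$ and $k=0$. If $k'\neq0$, then $|k'|\leq3Sr/(\dt K)$ and $\operatorname{dist}(k',\R\beta)\leq S/K$. By \eqref{eq: beta} and \eqref{eq: K},
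\[c\leq3S^{d-2}r/(\dt K^{d-2})\leq3(S/C_*)^{d-2},\]
which is false for large $C_*$.
\end{proof}

\subsection{Estimate of the Melnikov potential}
For $i\in\Z$ and $\zeta\in\R^{d-1}$, put
\[F_i(\zeta)=\int_\R V_0(q_u(t))\,\psi\big(K(q_u(t)-2\pi i,\ \varphi_u(t)+\zeta)\big)\,dt\geq0 .\]
Then $\cM_u(\xi)=\int V_0(q_u)\,dt-F(\xi)$, where $F(\xi)=\sum_{i\in\Z}\sum_{k\in\Z^{d-1}}F_i(\xi-2\pi k)$.

\medskip\noindent\textbf{Claim 2.} \emph{We have $F_0(0)\geq c/K$, and $F_i(\zeta)\leq CK^{-1}(1+|i|)^{-2}\|\zeta\|_u^{-d}$ for $\zeta\neq0$.}

\begin{proof}
Since $|\dot\gamma_u|\leq C$, the integrand of $F_0(0)$ is at least $c$ for $|t|\leq c/K$. This gives the first bound.

Let $E(t)$ be the length of the argument of $\psi$. As $|q_u|<\pi$, we have $K|q_u|\leq E$ and $|i|\leq E$. By \eqref{eq: sep}, $K|tv_u+\zeta|\leq CE$ and $K\dt|t|\leq CE\,(1+\dt|t|)$. Therefore
\[\|\zeta\|_u\leq\|tv_u+\zeta\|_u+\|tv_u\|_u\leq CE\,(1+\dt|t|).\]
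By \eqref{eq: sep} and the decay of $\psi$, the integrand is at most
\[C(1+\dt|t|)^{-d}(1+E)^{-d-4}\leq C\|\zeta\|_u^{-d}(1+|i|)^{-2}\big(1+K|tv_u+\zeta|\big)^{-2}.\]
The integral of the last factor is at most $C/K$, because $|v_u|\asymp1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lm: mel}]
Let $\|\xi\|_u=S$. By Claim 1, the points $\xi-2\pi k$ are $2S$-separated in the norm $\|\cdot\|_u$, and all have norm at least $S$. Comparing volumes in $\R^{d-1}$, we see that at most $(2^j+1)^{d-1}$ of them have norm at most $2^jS$. Hence $\sum_k\|\xi-2\pi k\|_u^{-d}\leq CS^{-d}$. By Claim 2, $F(\xi)\leq CS^{-d}/K$ and $F(0)\geq c/K$, with constants independent of $S$ and $C_*$. We choose $S$ so large that $F(\xi)\leq F(0)/2$, and then choose $C_*$ as in Claim 1.
\end{proof}

\end{document}
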